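\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\BB}{\mathbf B}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Similarity structures \\ and almost flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Gromov's almost flat manifold theorem to similarity structures, that is, to metrics on the universal cover of a closed manifold $M$ which are preserved up to constants by the deck transformations. Suppose that $\dim M\geq 3$ and that, at each point, the curvature is small at the scale of the smallest ball which projects onto $M$. Then $M$ is diffeomorphic to an infranilmanifold or to a Hopf manifold. This unites the theorem of Gromov and Ruh with Fried's classification of flat similarity manifolds. No bound on the size or on the collapsing of $M$ is required. As a consequence, Fried's classification is also stable among flat affine connections. We show that the theorem fails for surfaces, and that it fails in higher dimensions if the curvature is bounded on one side only. The proof rests on a conservation law for the distance to the boundary of the universal cover, which also gives a short proof of Fried's theorem.
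\end{abstract}

\section{Introduction}

\subsection{Similarity structures}

In this paper, $M$ is a closed connected manifold of dimension $n\geq 2$, with universal cover $\tilde M$ and deck group $\Gamma$. We call \emph{similarity structure} a Riemannian metric $g$ on $\tilde M$ such that $\gamma^*g=\rho(\gamma)^2g$ for all $\gamma\in\Gamma$, where $\rho:\Gamma\to\R_{>0}$ is a homomorphism. Up to a constant factor, this is the same as a closed Weyl connection on $M$. The structure is \emph{Riemannian} if $\rho$ is trivial. We write $K$ for the sectional curvature of $g$; an inequality on $K$ is meant for all planes at all points. The following examples will play a role.

\begin{example}
A \emph{Hopf manifold} is a compact quotient of $\R^n\setminus\{0\}$ by a discrete subgroup of $\R_{>0}\times O(n)$ acting freely. It is finitely covered by $S^1\times S^{n-1}$, and the Euclidean metric gives it a flat similarity structure.
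\end{example}

\begin{example}\label{exCone}
If $(N,g_N)$ is closed, the cone metric $dt^2+t^2g_N$ gives a similarity structure on $S^1\times N$. After multiplying $g_N$ by a large constant, it satisfies $K\leq 0$.
\end{example}

\begin{example}
An \emph{infranilmanifold} is a compact quotient of a simply connected nilpotent Lie group by a discrete group of isometries of a left-invariant metric, acting freely. It carries Riemannian metrics for which $|K|\,\mathrm{diam}^2$ is arbitrarily small.
\end{example}

Following the work of Belgun and Moroianu~\cite{BM} and of Matveev and Nikolayevsky~\cite{MN1,MN2}, Kourganoff~\cite{Kou} divided the non-Riemannian similarity structures into three classes: $\tilde M$ is flat, or it has irreducible holonomy, or it is the product of a Euclidean space with an incomplete irreducible manifold. The first class has been known since 1980.

\begin{thm}[Fried~\cite{Fri}]\label{thmFried}
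If a flat similarity structure is not Riemannian, then $\tilde M$ is isometric to the universal cover of $\R^n\setminus\{0\}$. In particular, for $n\geq 3$, $M$ is a Hopf manifold.
\end{thm}

The flat Riemannian structures are described by Bieberbach's theorem, which has a celebrated stable version.

\begin{thm}[Gromov~\cite{Gro}, Ruh~\cite{Ruh}]\label{thmGromov}
There is a constant $\eps>0$, depending only on $n$, such that every closed Riemannian $n$-manifold with $|K|\,\mathrm{diam}^2\leq\eps$ is diffeomorphic to an infranilmanifold.
\end{thm}

It is natural to ask for a statement which covers both theorems. A similarity structure has no diameter, since lengths are only defined up to a constant. However, one can measure at each $x\in\tilde M$ the radius which a ball centered at $x$ needs in order to project onto $M$:
\[ r(x)=\sup_{y\in\tilde M} d(x,\Gamma y). \]
The product $|K|\,r^2$ is $\Gamma$-invariant and does not change when $g$ is rescaled. For a Riemannian structure, $r$ lies between half the diameter and the diameter. Our main result is the following:

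\begin{thm}\label{thmMain}
For each $n\geq 3$ there is a constant $\eps_n>0$ with the following property. If a closed $n$-manifold carries a similarity structure with $|K|\,r^2\leq\eps_n$, then it is diffeomorphic to an infranilmanifold or to a Hopf manifold.
\end{thm}

Conversely, all these manifolds carry such structures. When $\rho$ is not trivial, $\tilde M$ is incomplete, and there is a second natural length: the distance $\delta(x)$ from $x$ to the boundary of the Cauchy completion. We will deduce Theorem~\ref{thmMain} from Theorem~\ref{thmGromov} and from the next statement, which is the heart of the paper.

\begin{thm}\label{thmHopf}
For each $n\geq 3$ there is a constant $\eps'_n>0$ with the following property. Consider a non-Riemannian similarity structure on a closed $n$-manifold, with $|K|\,\delta^2\leq\eps'_n$. Then there are a homomorphism $O:\Gamma\to O(n)$ and a diffeomorphism $F:\tilde M\to\R^n\setminus\{0\}$ such that
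\[ F(\gamma x)=\rho(\gamma)\,O(\gamma)\,F(x)\qquad\text{for all }\gamma\in\Gamma,\ x\in\tilde M. \]
\end{thm}

In particular, the group of ratios $\rho(\Gamma)$ is cyclic and the kernel of $\rho$ is finite. Belgun and Moroianu asked whether the third class above is empty. It is not~\cite{MN1}, but it stays at a definite distance from the first:

\begin{cor}
Under the assumptions of Theorem~\ref{thmHopf}, $\tilde M$ is flat or has irreducible holonomy.
\end{cor}

\begin{proof}
The function $|F|/\delta$ is $\Gamma$-invariant, hence bounded above and away from zero. So the level sets of $\delta$ are compact. In Kourganoff's third class, $\delta$ is constant along the Euclidean factor.
\end{proof}

\subsection{Affine manifolds}

Theorem~\ref{thmFried} may also be read as a classification of the closed affine manifolds whose holonomy is conformal. It survives when the holonomy is only almost conformal:

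\begin{thm}\label{thmAffine}
For each $n\geq 3$ there is a constant $\eps''_n>0$ with the following property. Let $\nabla^0$ be a flat torsion-free connection on a closed $n$-manifold $M$. If some similarity structure $g$ on $M$ satisfies $|\nabla^0g|\,r\leq\eps''_n$, then $M$ is diffeomorphic to an infranilmanifold or to a Hopf manifold.
\end{thm}

\subsection{The role of the assumptions}

The metric $\delta^{-2}g$ descends to $M$, and the assumption of Theorem~\ref{thmHopf} does not bound its diameter. A limit of such manifolds need not be compact, so Theorem~\ref{thmHopf} does not follow from Theorem~\ref{thmFried} by a limiting argument. In fact, small errors can accumulate over long distances and create topology:

\begin{thm}\label{thmExamples}
Let $\eps>0$.
\begin{enumerate}
\item Every closed orientable surface of genus at least $2$ carries a non-Riemannian similarity structure with $|K|\,\delta^2\leq\eps$.
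\item If $X$ is any closed manifold of dimension $n\geq 3$, the connected sum of $X$ with suitably many copies of $S^1\times S^{n-1}$ carries a non-Riemannian similarity structure with $K\delta^2\geq-\eps$.
\end{enumerate}
\end{thm}

We will see that $r\leq\delta$, so the same inequalities hold with $r$. Thus Theorems~\ref{thmMain} and~\ref{thmHopf} are false for $n=2$, although Theorems~\ref{thmFried} and~\ref{thmGromov} hold in that dimension. They are also false with only a lower bound on $K$, or with only an upper bound (Example~\ref{exCone}).

\bigskip\noindent\textbf{Related work.} The function $\delta$ already appears in~\cite{Fri}, and it is an important tool in~\cite{BM,MN2}. Gauduchon~\cite{Gau} showed by a Bochner argument that, for $n\geq3$, Ricci-flat non-Riemannian similarity structures come from cones. Our conservation law is of a similar nature. Theorem~\ref{thmGromov} has been extended to weaker curvature assumptions, see for example~\cite{Kap,CWY}, but we know of no earlier version for similarity structures. The condition on $|K|\,\delta^2$ is analogous to small quadratic curvature decay on complete manifolds, studied by Lott~\cite{Lot} and by Petrunin and Tuschmann~\cite{PT}. The examples of Theorem~\ref{thmExamples} are compact relatives of the surfaces in~\cite{Abr,Lot}.

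Our constants are obtained by compactness and are not effective. We do not treat non-closed Weyl connections, and we do not address the classification of Kourganoff's third class.

\subsection{Structure of the paper}

In Section~\ref{sectDelta}, we show that the vector field $\delta^{1-n}\nabla\delta$ has almost nonpositive divergence, while its total divergence on $M$ is zero. In Section~\ref{sectSmooth}, we smooth $\delta$ and reduce Theorem~\ref{thmMain} to Theorem~\ref{thmHopf}. In Section~\ref{sectConical}, we show that a definite amount of flux is lost wherever $\tilde M$ does not look like a punctured Euclidean space. In Section~\ref{sectNecks}, we show that this loss cannot be recovered elsewhere, and we prove Theorem~\ref{thmHopf}. Theorems~\ref{thmAffine} and~\ref{thmExamples} are proved in Sections~\ref{sectAffine} and~\ref{sectExamples}.

The constants $C$ and $c$, and those implicit in $O(\cdot)$, depend only on $n$. We write $B_a$ for the open ball of radius $a$ around $0$ in $\R^n$. A function $f$ on $\tilde M$ has \emph{weight one} if $f\circ\gamma=\rho(\gamma)f$. To \emph{normalize} $f(x)=1$ means to multiply $g$ by $f(x)^{-2}$ and $f$ by $f(x)^{-1}$, and to identify $T_x\tilde M$ isometrically with $\R^n$. We then write $f_x=f\circ\exp_x$.

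\section{The distance to the boundary}\label{sectDelta}

Until the end of Section~\ref{sectNecks}, we assume that $\rho$ is not trivial. Then $\tilde M$ is incomplete, since a deck transformation of ratio less than $1$ has no fixed point. The number $\delta(x)$ is the supremum of the radii of the compact balls centered at $x$. The functions $\delta$ and $r$ are positive, finite, $1$-Lipschitz and of weight one.

By the argument of the Hopf--Rinow theorem, $\exp_x$ is defined on the open ball of radius $\delta(x)$, and some unit speed geodesic $\sigma:[0,\delta(x))\to\tilde M$ issued from $x$ cannot be extended. We call it a \emph{ray}. It satisfies
\[ \delta(\sigma(t))=\delta(x)-t . \]
Hence $\nabla\delta=-\dot\sigma(0)$ at each point where $\delta$ is differentiable, and $|\nabla\delta|=1$ almost everywhere.

The continuous metric $\bar g=\delta^{-2}g$ and its volume measure $\mu=\delta^{-n}\vol_g$ descend to $M$. We denote by $D$ the diameter of $(M,\bar g)$, and by $\BB(x,R)$ its open balls.

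\begin{lemma}\label{lemmaRadius}
We have $1-e^{-D/2}\leq r/\delta\leq 1$.
\end{lemma}

\begin{proof}
Since $\delta$ is $1$-Lipschitz, a path from $x$ of $g$-length $L$ has $\bar g$-length at least $\log(1+L/\delta(x))$. If $L<\delta(x)$, its $\bar g$-length is at most $-\log(1-L/\delta(x))$. Seen from any point of $M$, the farthest point is at $\bar g$-distance between $D/2$ and $D$. Therefore $1-e^{-D/2}\leq r/\delta\leq e^D-1$. Finally, along a ray,
\[ r(x)\leq t+r(\sigma(t))\leq t+(e^D-1)(\delta(x)-t), \]
and we let $t$ tend to $\delta(x)$.
\end{proof}

\begin{prop}\label{propConcave}
Assume that $K\delta^2\geq-\eps$. Then, along each geodesic with arclength $s$, the function $\delta^2/2-(1+\eps)s^2/2$ is concave.
\end{prop}

\begin{proof}
Normalize $\delta(x)=1$. Choose a ray $\sigma$ from $x$, a number $T\in(0,1)$ and a unit vector $w$ at $x$. Extend $w$ to a parallel field $W$ along $\sigma$. Let $L(s)$ be the length of the path
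\[ t\in[0,T]\longmapsto\exp_{\sigma(t)}\big(s(1-t/T)W(t)\big), \]
and let $b(s)=L(s)+1-T$. Then $\delta(\exp_x sw)\leq b(s)$, with equality at $s=0$.

We have $b'(0)=-\langle w,\dot\sigma(0)\rangle$. Let $w^\perp$ be the part of $w$ orthogonal to $\dot\sigma(0)$. The second variation formula gives
\[ b''(0)\leq|w^\perp|^2\int_0^T\Big(\frac1{T^2}+\eps\,\frac{(1-t/T)^2}{(1-t)^2}\Big)dt\leq\Big(\frac1T+\eps\Big)|w^\perp|^2. \]
So $b^2/2$ is an upper barrier for $\delta^2/2$, with second derivative at most $1/T+\eps$ at $0$. Since $T$ is arbitrarily close to $1$, the result follows.
\end{proof}

It follows that $\Delta(\delta^2/2)\leq n(1+\eps)$ in the sense of distributions. Thus
\[ m=\delta^{-n}\big(n(1+\eps)\vol_g-\Delta(\delta^2/2)\big) \]
is a nonnegative measure. It is $\Gamma$-invariant, so we regard it as a measure on $M$.

Now consider the vector field $V=\delta^{1-n}\nabla\delta=\delta^{-n}\nabla(\delta^2/2)$. Since $|\nabla\delta|=1$, its divergence is the signed measure
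\[ \nu=n\eps\,\mu-m. \]
The exponent $1-n$ is the one for which $\langle V,\nabla\psi\rangle\vol_g$ descends to $M$ whenever $\psi$ does. So the divergence theorem holds on $M$, and gives our conservation law: for every Lipschitz function $\psi$ on $M$,
\begin{equation}\label{eqFlux}
\int_M\psi\,d\nu=-\int_M\langle V,\nabla\psi\rangle\,\vol_g .\qquad\text{In particular,}\quad\nu(M)=0.
\end{equation}

\begin{proof}[\textbf{The conservation law implies Fried's theorem}]
If $g$ is flat, we may take $\eps=0$, and~\eqref{eqFlux} gives $m=0$. Hence $\delta^2/2$ is smooth, with Laplacian $n$. Its Hessian is at most $g$, so it equals $g$. After a translation, the developing map $\tilde M\to\R^n$ therefore sends $\delta\nabla\delta$ to the position vector $z$, and $\delta=|z|$. This map is a local isometry from the complete metric $\bar g$ to the metric $|z|^{-2}|dz|^2$ on $\R^n\setminus\{0\}$. So it is a covering.
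\end{proof}

\section{Smoothing}\label{sectSmooth}

\subsection{A smoothing operator}

We use a variant of the smoothing of Cheeger and Gromov~\cite{CG}, with a kernel of variable width. Fix a smooth function $\phi:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and to $0$ on $[1/100,\infty)$.

Let $\lambda$ be a constant multiple of $\delta$ with $0<\lambda\leq\delta$. Assume that $|K|\lambda^2\leq\kappa$, where $\kappa$ is small in terms of $n$. If we normalize $\lambda(x)=1$, then $|K|\leq4\kappa$ on $\exp_x(B_{1/2})$. By Rauch's theorem, the metric $\exp_x^*g$ on $B_{1/2}$ is Euclidean up to $O(\kappa)$. We define a function $\hat\lambda$ of weight one by setting, in this normalization,
\[ \hat\lambda(x)=\int_{B_{1/2}}\phi\Big(\frac{|v|^2}{\lambda_x(v)^2}\Big)\,\lambda_x(v)^{1-n}\;d\vol_{\exp_x^*g}(v). \]
The integrand vanishes for $|v|\geq1/9$. Similarly, if $l\geq0$ is a $1$-Lipschitz function on $\R^n$ with $l(0)=1$, we set for $w$ near $0$
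\[ \hat l(w)=\int\phi\Big(\frac{|w-v|^2}{l(v)^2}\Big)\,l(v)^{1-n}\,dv. \]
If $l=1$, then $\hat l$ is a positive constant. If $l(v)=|v-p|$ with $|p|=1$, then, by homogeneity and rotational symmetry, $\hat l(w)=c_0|w-p|$ for a constant $c_0=c_0(n)>0$.

\begin{lemma}\label{lemmaSmooth}
The function $\hat\lambda$ is smooth. In the normalization $\lambda(x)=1$:
\begin{enumerate}
\item $c\leq\hat\lambda(x)\leq C$, and the gradient and Hessian of $\hat\lambda$ at $x$ are bounded by $C$.
\item If $|\lambda_x-l|\leq\eta$ on $B_{1/4}$, then the value, gradient and Hessian of $\hat\lambda$ at $x$ differ by $O(\kappa+\eta)$ from those of $\hat l$ at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x'$ close to $x$, the geodesics of length at most $1/8$ issued from $x'$ lift by $\exp_x$ to $B_{1/4}$, where they are determined by their endpoints. So $\hat\lambda(x')$ is given by the same integral as $\hat\lambda(x)$, with $|v|^2$ replaced by the squared length $q(x',v)$ of the lifted geodesic which ends at $v$. The function $q$ is smooth, and we may differentiate under the integral sign.

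At $x'=x$, the gradient of $q(\cdot,v)$ is $-2v$, and its Hessian is $2g+O(\kappa)$ by Hessian comparison. The volume density is $1+O(\kappa)$. Up to $O(\kappa)$, we therefore obtain the Euclidean formulas for the value, gradient and Hessian, with $\lambda_x$ in place of $l$. Their integrands are bounded, and are Lipschitz functions of the number $\lambda_x(v)\in[1/2,3/2]$. This proves both statements; the lower bound holds because $\phi=1$ near $0$.
\end{proof}

Recall that, for a positive function $f$ and a $g$-orthonormal pair $e_1,e_2$, the sectional curvature of $f^{-2}g$ on the plane they span is
\begin{equation}\label{eqConformal}
f^2K(e_1,e_2)+f\,\nabla^2f(e_1,e_1)+f\,\nabla^2f(e_2,e_2)-|\nabla f|^2 .
\end{equation}

\subsection{Theorem~\ref{thmHopf} implies Theorem~\ref{thmMain}}

Assume that $|K|\,r^2\leq\eps$. For a Riemannian structure, we have $|K|\,\mathrm{diam}^2\leq4\eps$, and Theorem~\ref{thmGromov} applies. So we keep assuming that $\rho$ is not trivial.

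Suppose first that $D\leq1$, and let $\lambda=D\delta$. By Lemma~\ref{lemmaRadius}, $r\geq\lambda/4$, so $|K|\lambda^2\leq16\eps$. Since $\lambda$ is $D$-Lipschitz, Lemma~\ref{lemmaSmooth} applies with $l=1$ and $\eta=D$. By~\eqref{eqConformal}, the smooth metric $\hat\lambda^{-2}g$ on $M$ has curvature $O(\eps+D)$. It is uniformly equivalent to $D^{-2}\bar g$, so its diameter is at most $C$. By Theorem~\ref{thmGromov}, there is a constant $D_0=D_0(n)\in(0,1]$ such that $M$ is an infranilmanifold whenever $D\leq D_0$ and $\eps$ is small.

If $D\geq D_0$, Lemma~\ref{lemmaRadius} gives $|K|\,\delta^2\leq\eps\,(1-e^{-D_0/2})^{-2}$. For small $\eps$, Theorem~\ref{thmHopf} shows that $M$ is a Hopf manifold. \qed

\section{Conical points}\label{sectConical}

In this section and the next one, we assume that $n\geq3$ and $|K|\,\delta^2\leq\eps$, with $\eps$ small. Set
\[ \tau=\hat\delta/c_0,\qquad h=\tau^{-2}g,\qquad\theta=d\log\tau . \]
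Then $h$ is a smooth metric on $M$, and $\theta$ is a closed $1$-form on $M$. By Lemma~\ref{lemmaSmooth} and~\eqref{eqConformal}, $h$ has bounded curvature and is uniformly equivalent to $\bar g$. So the Bishop--Gromov inequality gives, for $0<R'<R$,
\begin{equation}\label{eqDoubling}
\mu(\BB(x,R))\leq C(n,R,R')\,\mu(\BB(x,R')).
\end{equation}

\begin{definition}
A point $x\in\tilde M$ is \emph{$\eta$-conical} if, in the normalization $\delta(x)=1$, there is a unit vector $p$ such that $\big|\delta_x(v)-|v-p|\big|\leq\eta$ for all $v\in B_{1/4}$.
\end{definition}

This condition is closed and $\Gamma$-invariant, so we also use it for points of $M$.

\begin{lemma}\label{lemmaJet}
Let $x$ be $\eta$-conical, with $\eta$ small and $\eps\leq\eta$. Normalize $\delta(x)=1$. Then at $x$:
\begin{enumerate}
\item $\tau=1+O(\eta)$ and $|\nabla\tau|=1+O(\eta)$.
\item The level hypersurface of $\tau$, with the metric induced by $h$, has sectional curvature $1+O(\eta)$.
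\item If $\delta$ is differentiable at $x$, then $|\nabla\delta-\nabla\tau|=O(\sqrt\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lemmaSmooth}, up to $O(\eta)$ we have $\tau=1$, $\nabla\tau=-p$ and $\nabla^2\tau=g-p\otimes p$. This gives the first statement. It also shows that the shape operator of the level hypersurface is the identity up to $O(\eta)$. The second statement now follows from the Gauss equation, since $\tau$ is constant along the hypersurface.

For the third one, let $w=-\nabla\delta$ be the direction of the ray from $x$. Then $\delta_x(w/5)=4/5$, so $|w/5-p|\leq4/5+\eta$. Squaring gives $\langle w,p\rangle\geq1-O(\eta)$.
\end{proof}

\begin{prop}\label{propDefect}
For each $\eta>0$ there is $\beta=\beta(n,\eta)>0$ with the following property. If $\eps\leq\beta$, then every $x\in M$ such that $m(\BB(x,1))\leq\beta\,\mu(\BB(x,1))$ is $\eta$-conical.
\end{prop}

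\begin{proof}
Since $M$ may be collapsed, we first transfer the assumption to an exponential chart. For a point $y$, normalize $\delta(y)=1$, and let $a(y)$ be the mass on $B_{1/2}$ of the pullback of $m$ by the local diffeomorphism $\exp_y$.

Let $Y=\BB(x,1/20)$. Let $\mathcal G$ be the set of geodesic segments of the connection on $M$ whose origin $y$ lies in $Y$ and whose length is less than $\delta(y)/2$. These segments have $\bar g$-length less than $\log2$, so their endpoints lie in $\BB(x,1)$. The map $\mathcal G\to M\times M$ given by the origin and the endpoint is a local diffeomorphism. Pull back $\mu\otimes m$ by this map.

Integrating first over the endpoint, we find that the total mass of $\mathcal G$ is $\int_Ya\,d\mu$. Now fix instead the endpoint $z$, and normalize $\delta(z)=1$. The reversed segments are given by vectors in the unit ball at $z$, and $\delta\geq1/3$ along them. So the Jacobian of $\exp_z$ at these vectors is at most $2$, and the integral over the origin is at most $C$. With~\eqref{eqDoubling}, we obtain
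\[ \int_Ya\,d\mu\leq C\,m(\BB(x,1))\leq C\beta\,\mu(Y). \]
Thus $a(y)\leq C\beta$ for some $y\in Y$. We may choose lifts to $\tilde M$ with $d(x,y)\leq\delta(y)/19$.

Suppose now that the proposition is false. We get a sequence of structures with $\eps_j\to0$, and points $x_j,y_j$ as above, such that $a(y_j)\to0$ and $x_j$ is not $\eta$-conical. Normalize $\delta(y_j)=1$. On $B_{1/2}$, the metrics $g_j=\exp_{y_j}^*g$ converge uniformly to the Euclidean metric. After extraction, the functions $\delta_{y_j}$ converge uniformly to a $1$-Lipschitz function $l$, and their gradients converge weakly.

The minimizing $g_j$-geodesics between two given points converge to the straight segment. By Proposition~\ref{propConcave}, $l^2-|v|^2$ is therefore concave. Since $a(y_j)\to0$, we also have $\Delta(l^2/2)=n$ in the sense of distributions. A concave harmonic function is affine, so for some vector $p$,
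\[ l(v)^2=1-2\langle p,v\rangle+|v|^2 . \]
We have $|p|\leq1$, because $l$ is $1$-Lipschitz. A limit $w$ of the directions of the rays from $y_j$ satisfies $l(tw)=1-t$, hence $\langle p,w\rangle=1$. So $|p|=1$ and $l(v)=|v-p|$.

Finally, the restriction of $\exp_{x_j}$ to the ball of radius $\delta(x_j)/4$ lifts by $\exp_{y_j}$ to a map with values in $B_{6/19}$. These lifts are local diffeomorphisms whose differentials tend to be orthogonal, so a subsequence converges to a Euclidean isometry. Hence $x_j$ is $\eta$-conical for some large $j$, which is a contradiction.
\end{proof}

\section{Necks}\label{sectNecks}

In this section, we prove Theorem~\ref{thmHopf}. The identity $\nu(M)=0$ and Proposition~\ref{propDefect} only show that \emph{most} points are conical. A very long conical region could produce enough flux, through the term $n\eps\mu$, to balance the loss at the other points. This is what happens for surfaces. For $n\geq3$, we will exclude it by using the rigidity of the round sphere.

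\subsection{Almost round spheres}

The next lemma is a standard consequence of convergence theory. Maps given by eigenfunctions are a classical tool in sphere theorems, see for example~\cite{Pet2}.

\begin{lemma}\label{lemmaSphere}
Let $S$ be a closed simply connected manifold of dimension $n-1\geq2$, with sectional curvature in $[1-\eta,1+\eta]$.
\begin{enumerate}
\item The volume of $S$ tends to that of the unit sphere $S^{n-1}$ as $\eta\to0$, uniformly in $S$.
\item Let $E$ be the sum of the eigenspaces of the Laplacian of $S$ with eigenvalues in $[1,2n-1]$, with the $L^2$ inner product. For small $\eta$, these eigenvalues are close to $n-1$, and $\dim E=n$. Moreover, if $\mathrm{ev}_x\in E^*$ is the evaluation at $x$, then $x\mapsto\mathrm{ev}_x/|\mathrm{ev}_x|$ is a diffeomorphism from $S$ onto the unit sphere of $E^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The diameter of $S$ is bounded by Myers' theorem, and its injectivity radius is at least $\pi/\sqrt{1+\eta}$ by Klingenberg's theorem. By the Cheeger--Gromov compactness theorem (see~\cite{Pet1}), any sequence of such manifolds with $\eta\to0$ subconverges in the $C^{1,\alpha}$ topology. By Rauch's theorem the limit is locally isometric to the unit sphere, so it is the unit sphere.

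The volumes and the eigenvalues converge, and the eigenfunctions subconverge in $C^1$ by the Schauder estimates. On the unit sphere, the first three distinct eigenvalues are $0$, $n-1$ and $2n$, and $E$ is the space of linear functions. The lemma follows.
\end{proof}

\subsection{The flux along a neck}

Fix a small constant $\eta_0=\eta_0(n)$, and assume that $\eps\leq\eta_0$. Let $Z\subseteq M$ be the open set of points which are not $\eta_0$-conical. In this subsection and the next one, we assume that $Z$ is not empty. Distances in $M$ refer to $\bar g$, and we write $Z_R$ for the set of points at distance at most $R$ from $Z$.

Outside $\overline Z$, the metrics $h$ and $\bar g$ agree up to $O(\eta_0)$, and $\ker\theta$ defines a foliation whose leaves have curvature $1+O(\eta_0)$. Let $\xi$ be the vector field orthogonal to the leaves with $\theta(\xi)=1$. Its flow sends leaves to leaves, since $\theta$ is closed. Both $\xi$ and $\theta$ have norm at most $2$.

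If $x\notin Z_5$, the geodesics of the leaf through $x$ which start at $x$ are defined up to $h$-length $4$. The leaf has dimension at least $2$, so by Myers' argument none of them minimizes up to length $7/2$. Hence this leaf is compact, has diameter less than $4$, and has finite fundamental group.

Let $\mathcal N$ be the union of the leaves contained in $M\setminus Z_5$. It is open, and it contains $M\setminus Z_9$. We call its connected components \emph{necks}. A neck is swept out by the flow of $\xi$, starting from any of its leaves $S$. This leaf cannot come back to itself, for then the neck would be compact and equal to $M$. So the flow identifies the neck with a product $S\times(a,b)$, on which $\theta=dt$. Set
\[ v=\frac{\vol(S^{n-1})}{|\pi_1(S)|}. \]
By Lemmas~\ref{lemmaJet} and~\ref{lemmaSphere}, if $\eta_0$ is small enough, every slab $S\times(s,s+1)$ in the neck has $\mu$-measure between $v/2$ and $2v$. In particular, $a$ and $b$ are finite. The flow extends to the times $a$ and $b$, and the two limit leaves meet $Z_5$. Therefore
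\begin{equation}\label{eqEnds}
\text{the points of a neck with $t\leq a+1$ or $t\geq b-1$ belong to $Z_{11}$.}
\end{equation}

We say that the neck is \emph{long} if $b-a\geq2$. Let $H(t)=\min(1,\max(0,t))$. For a long neck and $a\leq s\leq s'\leq b-1$, define
\[ \psi_{s,s'}=H(t-s)-H(t-s'). \]
Extended by zero, this is a Lipschitz function on $M$ with values in $[0,1]$. The main point of the following lemma is that the bound does not depend on the length of the neck.

\begin{lemma}\label{lemmaNeck}
For each $\alpha>0$, if $\eps$ is small enough in terms of $n$ and $\alpha$, then every long neck satisfies
\[ \int_M\psi_{a,b-1}\,d\nu\leq\alpha\,v . \]
\end{lemma}

\begin{proof}
For $s\in[a,b-1]$, consider the flux
\[ \Phi(s)=\int_{S\times(s,s+1)}\langle V,\nabla t\rangle\,\vol_g . \]
By~\eqref{eqFlux}, we have $\Phi(s')-\Phi(s)=\int\psi_{s,s'}\,d\nu$. Since $\nu\leq n\eps\mu$, this gives
\begin{equation}\label{eqGain}
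\Phi(s')-\Phi(s)\leq C\eps v\qquad\text{if }0\leq s'-s\leq6 .
\end{equation}
We write $o(1)$ for quantities which tend to $0$ with $\eps$, uniformly over all necks in all structures of dimension $n$.

We claim that if $\Phi(s+6)\geq\Phi(s)$, then $\Phi(s)$ and $\Phi(s+6)$ are both equal to $(1+o(1))v$. Indeed, in this case $\int\psi_{s,s+6}\,d\nu\geq0$, so
\[ m\big(S\times(s+1,s+6)\big)\leq n\eps\int\psi_{s,s+6}\,d\mu\leq C\eps v . \]
Let $x$ be a point of the slab $\Sigma=S\times(s+3,s+4)$. The ball $\BB(x,1)$ is contained in $S\times(s+1,s+6)$. The ball $\BB(x,7)$ contains $\Sigma$, so $\mu(\BB(x,1))\geq cv$ by~\eqref{eqDoubling}. Proposition~\ref{propDefect} now shows that all points of $\Sigma$ are $o(1)$-conical.

By Lemma~\ref{lemmaJet}, almost everywhere on $\Sigma$, the density $\langle V,\nabla t\rangle\vol_g$ equals $1+o(1)$ times the product of $dt$ with the $h$-volume of the leaves. By Lemma~\ref{lemmaSphere}, applied to their universal covers, these leaves have volume $(1+o(1))v$. Thus $\Phi(s+3)=(1+o(1))v$. On the other hand, by~\eqref{eqGain},
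\[ \Phi(s+3)-C\eps v\leq\Phi(s)\leq\Phi(s+6)\leq\Phi(s+3)+C\eps v . \]
This proves the claim.

Now consider the finite sequence $\Phi(a),\Phi(a+6),\Phi(a+12),\dots$ It decreases before its first nondecreasing step, and it decreases after its last one. By the claim, the values at both ends of any nondecreasing step are $(1+o(1))v$. So the last term exceeds the first by at most $o(1)v$; this is also true if there is no nondecreasing step. Using~\eqref{eqGain} once more for the remaining interval, we obtain $\Phi(b-1)-\Phi(a)\leq o(1)v$.
\end{proof}

\subsection{All points are conical}

\begin{prop}\label{propAllConical}
If $\eps$ is small enough in terms of $n$, then $Z$ is empty.
\end{prop}

\begin{proof}
Assume the contrary. Index the long necks by $i$, and let $\psi_i$ and $v_i$ be the corresponding functions $\psi_{a,b-1}$ and numbers $v$. Let $\psi=\sum_i\psi_i$. By~\eqref{eqEnds}, $\psi=1$ outside $Z_{11}$. Moreover, $\psi=0$ on $Z_5$. Hence
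\begin{equation}\label{eqOutside}
\int_M(1-\psi)\,d\nu\leq n\eps\,\mu(Z_{11})-m(Z_1).
\end{equation}

Choose a maximal family of points $z_j\in Z$ at mutual distances at least $2$. The balls $\BB(z_j,1)$ are disjoint and contained in $Z_1$, and the balls $\BB(z_j,14)$ cover $Z_{11}$. We may assume that $\eps\leq\beta_0$, where $\beta_0=\beta(n,\eta_0)$. Then Proposition~\ref{propDefect} and~\eqref{eqDoubling} give
\[ m(Z_1)\geq\beta_0\sum_j\mu(\BB(z_j,1))\geq c_1\,\mu(Z_{11}), \]
where $c_1>0$ depends only on $n$.

The first slabs $S\times(a,a+1)$ of the long necks are disjoint and lie in $Z_{11}$, so $\sum_iv_i\leq2\mu(Z_{11})$. Apply Lemma~\ref{lemmaNeck} with $\alpha=c_1/4$, and add the resulting inequalities to~\eqref{eqOutside}. We obtain
\[ 0=\nu(M)\leq\Big(n\eps-c_1+\frac{c_1}2\Big)\mu(Z_{11}). \]
Since $\mu(Z_{11})>0$, this is impossible for $\eps<c_1/(2n)$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thmHopf}}

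By Proposition~\ref{propAllConical}, the vector field $\xi$ is defined on all of $M$, so its lift to $\tilde M$ is complete. Its flow identifies $\tilde M$ with a product $S\times\R$, where the second coordinate is $t=\log\tau$. Each level set $S_t$ is connected and simply connected. For the metric $h$ it is complete, with curvature $1+O(\eta_0)$, so it is compact. An element $\gamma\in\Gamma$ maps $S_t$ isometrically onto $S_{t+\log\rho(\gamma)}$. Since $\Gamma$ acts properly on $\tilde M$ and $S$ is compact, the action of $\Gamma$ on $\R$ by these translations is proper.

Let $E_t$ be the space associated to $S_t$ by Lemma~\ref{lemmaSphere}. Its eigenvalues are separated from the rest of the spectrum, so the spectral projection onto $E_t$ depends smoothly on $t$. The duals $E_t^*$ thus form a smooth Euclidean vector bundle $E^*\to\R$ of rank $n$, on which $\Gamma$ acts by isometric bundle maps.

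Because the action on $\R$ is proper, we can average a metric connection on $E^*$ to make it $\Gamma$-invariant. Parallel transport along $\R$ then gives an identification $E^*=\R\times\R^n$, in which $\gamma$ acts by
\[ (t,u)\mapsto\big(t+\log\rho(\gamma),\,O(\gamma)u\big) \]
for a homomorphism $O:\Gamma\to O(n)$. Define
\[ F(x)=\tau(x)\,\frac{\mathrm{ev}_x}{|\mathrm{ev}_x|}\in\R^n\setminus\{0\}. \]
By Lemma~\ref{lemmaSphere}, $F$ maps $S_t$ diffeomorphically onto the sphere of radius $e^t$. So $F$ is a diffeomorphism, and it is equivariant by construction. This proves Theorem~\ref{thmHopf}, and therefore Theorem~\ref{thmMain}. \qed

\section{Affine manifolds with almost conformal holonomy}\label{sectAffine}

We now prove Theorem~\ref{thmAffine}, by smoothing $g$ in affine charts. Assume that $|\nabla^0g|\,r\leq\eps$, with $\eps$ small, and normalize $r(x)=1$. The $g$-balls around $x$ of radius less than $1$ are compact, by Lemma~\ref{lemmaRadius} or by completeness in the Riemannian case.

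As long as a $\nabla^0$-geodesic issued from $x$ has length at most $3/4$, we have $1/4\leq r\leq7/4$ along it, and parallel transport changes $g$ by $O(\eps)$. So the exponential map of $\nabla^0$ is defined on $B_{1/2}$. It is a local affine diffeomorphism, and in this chart $g_v=g_0+O(\eps)$, where $g_0$ is the Euclidean metric. For $w$ near $0$, set
\[ k(w,v)=\phi\Big(\frac{g_v(w-v,w-v)}{r(v)^2}\Big),\qquad g'_w=\frac{\int k(w,v)\,g_v\,dv}{\int k(w,v)\,dv}. \]
These formulas do not depend on the affine chart, and they commute with the rescaling of $g$. So they define a smooth similarity structure $g'$ on $M$.

The first two derivatives of $k$ in $w$ are bounded, and the denominator is at least $c$. Hence $g'-g_0$ and its first two derivatives at $0$ are $O(\eps)$. Thus the curvature of $g'$ at $x$ is $O(\eps)$. Moreover, $g'=(1+O(\eps))g$ everywhere, so the function $r'$ associated to $g'$ is at most $2r$. Theorem~\ref{thmMain} applies to $g'$. \qed

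\section{Surfaces and one-sided bounds}\label{sectExamples}

In this section, we prove Theorem~\ref{thmExamples}. We will glue Riemannian pieces along boundary spheres near which they are Euclidean. An \emph{outer boundary} of radius $s$ has a collar isometric to the inside of a Euclidean sphere of radius $s$, and an \emph{inner boundary} has a collar isometric to the outside. Any outer boundary can be glued to any inner boundary by a similarity, whatever their radii. If no boundary is left, the result is a closed manifold with a similarity structure.

\bigskip\noindent\textbf{Punctures.} To create an inner boundary of small radius $s$ at a point of a Riemannian manifold, we work in normal coordinates. With a cutoff function at scale $s$, we make the metric Euclidean on $B_{2s}$ and leave it unchanged outside $B_{3s}$. Then we remove $B_s$. The original metric is Euclidean up to a term of second order, so the new curvature is bounded independently of $s$. If the metric was flat near the point, it remains flat.

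\bigskip\noindent\textbf{A slowly opening cylinder.} Let $\eps'=\eps/36$. Choose a smooth function $\chi:[0,\infty)\to[0,1]$, supported in $(1,T+1)$ and equal to $1$ on $[2,T]$. For $a\in[0,1]$, solve
\[ f''=a\,\eps'\chi\,f/t^2,\qquad f=1\text{ on }[0,1]. \]
The slope $f'$ is nondecreasing, and constant for $t\geq T+1$. For $a=0$ it vanishes. For $a=1$, the function $f$ grows at least linearly from $t=3$ on, at a rate independent of $T$. So $f''$ is at least a fixed multiple of $1/t$ on $[3,T]$, and the final slope exceeds $1$ if $T$ is large. Fix such a $T$, choose $a$ so that the final slope is exactly $1$, and extend $f$ to an even function.

The metric $dt^2+f^2g_{S^{n-1}}$ has radial curvature $-f''/f\in[-\eps'/t^2,0]$. For $n\geq3$, its tangential curvature is $(1-f'^2)/f^2\geq0$. It is a round cylinder for $|t|\leq1$, and it is Euclidean for $|t|\geq T+1$. Choose $t_1>T+1$ so large that $R=f(t_1)$ satisfies $t_1+5\leq2R$. Let $Q$ be the piece $\{|t|\leq t_1\}$, with a puncture of small radius $s$ at a point of $\{t=0\}$. It has two outer boundaries of radius $R$, and one inner boundary.

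\bigskip\noindent\textbf{Handles.} Glue one outer boundary of $Q$ to its inner boundary, in an orientable way. We obtain a \emph{handle}, diffeomorphic to $S^1\times S^{n-1}$ minus a ball, with one outer boundary left.

Suppose that an outer boundary of $Q$ is glued to an inner boundary of radius $s'$. From any point of this sphere, we can cross a copy of $Q$, rescaled by $s'/R$, and reach its inner boundary by a path of length at most $2s'$. That inner boundary has radius $s's/R\leq s'/2$, and it is again glued to a copy of $Q$. Repeating, we get a path of length at most $4s'$ in the universal cover which does not converge. Hence $\delta\leq4s'$ on the original sphere.

In particular, for small $s$, we have $\delta\leq|t|+5$ on $Q$, and so $\delta\leq6|t|$ where $|t|\geq1$. In the region modified by the puncture, $\delta=O(s)$ and the curvature is bounded. Therefore, for small $s$, a handle satisfies $K\delta^2\geq-\eps$. If $n=2$, it even satisfies $|K|\,\delta^2\leq\eps$.

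\bigskip\noindent\textbf{End of the proof of Theorem~\ref{thmExamples}.} For the first statement, puncture a flat torus at any positive number of points, and glue a handle to each puncture.

For the second one, choose any Riemannian metric on $X$, a small number $s'$, and a maximal family of points at mutual distances at least $10s'$. Make a puncture of radius $s'$ at each of them, and glue in a handle. On the punctured manifold $X$, we have $\delta=O(s')$, and the curvature is bounded independently of $s'$. So $|K|\,\delta^2\leq\eps$ there when $s'$ is small. In both cases the structure is not Riemannian, since the loop in a handle has ratio $s/R\neq1$. \qed

\end{document}
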